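\documentclass[a4paper,envcountsect,envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\qu}{\mathsf Q}
\newcommand{\U}{\mathbin{\mathsf U}}
\newcommand{\E}{\mathsf E\,}
\newcommand{\Al}{\mathsf A\,}
\newcommand{\TCTL}{\ensuremath{\mathsf{TCTL}_{\mathrm{int}}}}
\newcommand{\CP}[1]{\mathrm C_{#1}\mathrm P}
\newcommand{\EXPC}{\ensuremath{\mathrm{EXP}^{\CP{h}}}}
\newcommand{\AEXP}{\ensuremath{\mathrm{AEXP}_{\mathrm{poly}}}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{Model Checking Polynomial Interrupt Timed Automata
in the Exponential Counting Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
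\institute{}

\begin{document}
\maketitle

\begin{abstract}
Polynomial Interrupt Timed Automata (PolITA) are hybrid automata whose
clocks are arranged in priority levels and constrained by polynomials.
B\'erard, Haddad, Picaronny, Safey El Din and Sassolas showed that a
timed version of CTL can be checked on them in 2EXPTIME. We prove that
this problem is polynomial-time equivalent to the first-order theory of
reals, and that both problems lie in a fixed level of the exponential
counting hierarchy, a subclass of EXPSPACE. The level depends neither on
the number of clocks nor on the number of quantifier alternations. The
bound is also new for the theory of reals. It rests on a
\emph{cylindrical decomposition} that can be sampled by threshold
circuits of constant depth. Finally, we show that the linear case is
complete for alternating exponential time with polynomially many
alternations.
\end{abstract}

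\section{Introduction}

\paragraph{Interrupt Timed Automata.}
Reachability is decidable for timed automata~\cite{AD94}, but not once
clocks may be stopped~\cite{HKPV98}. Interrupt Timed
Automata~\cite{BH09,BHS12} recover decidability by arranging the clocks
in levels, only one of which runs at a time. B\'erard, Haddad, Picaronny,
Safey El Din and Sassolas~\cite{BHPSS15,BHPSS21} allowed polynomial
guards and updates, which gives the class PolITA. Their main theorem
decides whether an automaton $\A$ satisfies a formula $\psi$ of the logic
\TCTL{} in time $(|\A|\cdot|\psi|\cdot d)^{2^{O(n)}}$, for $n$ clocks and
degree $d$, hence in 2EXPTIME. For the special case of reachability,
B\'erard and Haddad~\cite{BH22} later obtained EXPSPACE. For model
checking we know of no improvement on 2EXPTIME.

\paragraph{The theory of reals.}
The procedure of~\cite{BHPSS15} adapts Collins' cylindrical
decomposition~\cite{Col75} for the first-order theory of reals. This
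theory is in EXPSPACE~\cite{BKR86,Ren92}, and it is hard for alternating
exponential time with polynomially many alternations~\cite{Ber80}. Some
fragments have recently been placed in the counting hierarchy
$\mathrm{CH}=\bigcup_h\CP{h}$. Andrews, Garg and Schost~\cite{AGS26} did
so for polynomial systems over $\C$, and the preprints of
Meiburg~\cite{Mei26} and OpenAI~\cite{OAI26} for existential and
existential--universal sentences over $\R$. For each fixed $k$, Meiburg
places sentences with $k$ quantifier blocks in $\CP{9k+17}$. This level
grows with $k$, and we know of no earlier bound below EXPSPACE for the
full theory.

\paragraph{Contribution.}
We prove that model checking \TCTL{} over PolITA belongs to \EXPC{} for
an absolute constant $h$ (Theorem~\ref{thm:main}). The proof has two
parts. First, the problem is polynomial-time equivalent to the theory of
reals. The reason is that, along one clock, a formula changes its truth
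value only exponentially often, although the decomposition may have doubly
exponentially many cells. Second, the full theory of reals belongs to
\EXPC{} (Theorem~\ref{thm:reals}). In particular, neither problem is
EXPSPACE-hard unless the exponential counting hierarchy collapses.

Eliminating the variables one after the other would cost new counting
levels for each variable. We avoid this with a projection operator made
only of products and resultants, and with a method to evaluate a whole
tree of such operations at once.

Several ideas come from earlier work. Computing a resultant in constant
depth through power sums is due to Andrews and Wigderson~\cite{AW24}, and
doing so along a homotopy to~\cite{AGS26}. Testing real roots through the
sign of a resultant, with a rational approximation of the sign
function~\cite{New64} and integer labels for the roots, appears
in~\cite{Mei26}. Describing cells by an order of vanishing goes back to
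the projections of McCallum and Lazard (see~\cite{MPP19}), and our lifting
step uses Canny's perturbation~\cite{Can90}. Boolean quantifiers are
removed as in Toda's theorem~\cite{Tod91,AH94}. Our bound on the length of
paths extends the counting arguments used for reachability
in~\cite{BHS12,BH22}. None of the proofs below relies on the results
of~\cite{AGS26,Mei26,OAI26}.

\paragraph{Outline.}
Section~\ref{sec:def} recalls the model and the problem.
Section~\ref{sec:cad} builds the decomposition and decides the theory of
reals. Section~\ref{sec:verif} reduces model checking to this theory.
Section~\ref{sec:lower} gives the converse reduction and treats
parameters, and Section~\ref{sec:conc} concludes.

\section{Polynomial ITA}\label{sec:def}

\subsection{Definition}

We use the model of~\cite{BHPSS15}, without action labels and final
states, which play no role here. A \emph{constraint} has the form
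$P\bowtie0$, where $P$ is a polynomial with rational coefficients and
${\bowtie}\in\{<,\le,=,\ge,>\}$.

\begin{definition}[PolITA]
A PolITA $\A$ has clocks $x_1,\dots,x_n$, a finite set $Q$ of states with
an initial state $q_0$, a \emph{level} $\lambda(q)\in\{1,\dots,n\}$ for
each state, and a finite set $\Delta$ of transitions. A transition from a
state of level $k$ to a state of level $k'$ is guarded by a conjunction of
constraints on $x_1,\dots,x_k$. It sets $x_i$ to $0$ for $i>\min(k,k')$.
If $k\le k'$, it may also perform an \emph{assignment}
$x_k:=P(x_1,\dots,x_{k-1})$. It leaves the other clocks unchanged.
\end{definition}

In a state of level $k$, the clocks above $x_k$ are zero. So we write a
\emph{configuration} as $(q,a,y)$, where $k=\lambda(q)$, $a\in\R^{k-1}$
lists the values of $x_1,\dots,x_{k-1}$ and $y\in\R$ is the value of
$x_k$. Initially the state is $q_0$ and all clocks are zero. A \emph{time
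step} leads from $(q,a,y)$ to $(q,a,y+t)$ for some $t\ge0$. A
\emph{discrete step} fires a transition whose guard holds.

A \emph{run} alternates time steps and discrete steps. Either it has
infinitely many discrete steps, or it ends by letting time pass forever.
(These are the runs represented by the infinite paths of the finite
abstraction in~\cite{BHPSS15}.) Its \emph{positions} are all the
occurrences of configurations along it, including those inside time
steps, in their natural order.

\subsection{Verification problems for PolITA}

States are labelled by atomic propositions, among which are their own
names.

\begin{definition}
The formulas of \TCTL{} are built from atomic propositions and
constraints with $\neg$, $\wedge$, $\E\varphi\U\chi$ and
$\Al\varphi\U\chi$. A run satisfies $\varphi\U\chi$ if some position
satisfies $\chi$ and all earlier positions satisfy $\varphi\vee\chi$. A
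configuration satisfies $\E\varphi\U\chi$ (resp.\ $\Al\varphi\U\chi$) if
some run (resp.\ every run) from it satisfies $\varphi\U\chi$.
\end{definition}

We write $\mathsf{EF}\,\chi$ for $\E\mathit{true}\U\chi$. The \emph{model
checking problem} asks whether the initial configuration of $\A$ satisfies
$\psi$. Polynomials are lists of monomials, and both coefficients and
exponents may be written in binary. An instance is \emph{linear} if all
its polynomials have degree at most one.

The counting hierarchy is defined by $\CP0=\mathrm P$ and
$\CP{h+1}=\mathrm{PP}^{\CP h}$. The class \EXPC{} consists of the problems
solvable in time $2^{L^{O(1)}}$ on inputs of length $L$, with an oracle in
$\CP h$ and no restriction on the length of queries. These classes form
the \emph{exponential counting hierarchy}. Since
$\mathrm{CH}\subseteq\mathrm{PSPACE}$,
\[
\EXPC\subseteq\mathrm{EXPSPACE}\subseteq\mathrm{2EXPTIME}.
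\]
We write \AEXP{} for alternating time $2^{L^{O(1)}}$ with $L^{O(1)}$
alternations. All reductions are polynomial-time many-one reductions.

\section{Cylindrical decomposition in the counting hierarchy}
\label{sec:cad}

A sentence over $(\R,+,\times,<,0,1)$ can be put in polynomial time in the
form
\[
\Phi=\qu_1x_1\cdots\qu_nx_n\;\phi ,\qquad \qu_i\in\{\exists,\forall\},
\]
where $\phi$ is a Boolean combination of sign conditions on polynomials
$p_1,\dots,p_s\in\Z[x_1,\dots,x_n]$. By naming subterms with new
variables, one may take them of degree at most two. This section proves
the following result.

\begin{theorem}\label{thm:reals}
There is a constant $h$ such that the first-order theory of reals belongs
to \EXPC.
\end{theorem}

Subsection~\ref{sub:alg} develops the algorithmic tools.
Subsection~\ref{sub:build} builds the decomposition by an elimination step
and a lifting step. Subsection~\ref{sub:decide} uses it to decide $\Phi$.

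\subsection{Algorithms on explicit polynomials}\label{sub:alg}

Let $L$ be the length of the input. A quantity is \emph{short} if it is at
most $2^{L^{O(1)}}$ and \emph{long} if it is at most $2^{2^{L^{O(1)}}}$,
with constants independent of the input. A string is short if its length
is. Thus a long integer is written as a short string, and the number of
short strings is long.

All families below are indexed by the input and by a short string. A
predicate, or a function whose values are short strings, is
\emph{explicit} if it is computable in short time with an oracle in CH. A
family of integers is explicit if their binary lengths are long and their
signs and individual bits are explicit. Rationals are given by numerators
and denominators. A family of (Laurent) polynomials in $L^{O(1)}$
variables is explicit if the exponents are long and the coefficients are
explicit. In these terms, Theorem~\ref{thm:reals} says that the truth of
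$\Phi$ is explicit.

\begin{lemma}\label{lem:closure}
Explicit predicates are closed under Boolean operations and under
existential, universal and majority quantification over a short string.
Explicit polynomials are closed under sums and products with a long number
of terms, substitution, derivatives of any order and extraction of
coefficients. Their degrees are explicit. An explicit family of rationals
with integer values is an explicit family of integers.
\end{lemma}

\begin{proof}
This is standard, see~\cite{ABKM09,Bur09}. Once the input is padded to a
short length, an explicit predicate is in CH, and a quantifier costs one
level. Iterated addition, iterated multiplication and division of
integers have DLOGTIME-uniform threshold circuits of constant depth and
polynomial size~\cite{HAB02}. On a table of long size the gates of such a
circuit have short addresses, so each layer is evaluated by a quantifier.
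Rationals are handled with a common denominator. Products of polynomials
reduce to products of integers by Kronecker substitution. The other
operations are combinations of the preceding ones. \qed
\end{proof}

Each use of this lemma may raise the level of the oracle, so it can only
be applied a constant number of times in succession. The next lemma
handles recursions of unbounded depth.

\begin{lemma}\label{lem:tree}
Consider an explicit rooted tree with a short number of nodes. Each node
$v$ carries rationals $f_v(i)$ indexed by short strings. Assume that each
$f_v(i)$ is a polynomial in the numbers carried by the children of $v$, of
degree at most one in the numbers of each child, and that the coefficients
of these polynomials form an explicit family. (At a leaf the polynomial is
a constant.) Then the numbers carried by the root are explicit.
\end{lemma}

\begin{proof}
Add an index $*$ with $f_v(*)=1$. The hypothesis then reads
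\[
f_v(i)=\sum_{(i_c)_c}g_v\bigl(i,(i_c)_c\bigr)\prod_cf_c(i_c),
\]
where $c$ ranges over the children of $v$ and $g$ is explicit. Unfolding
gives
\[
f_{\mathrm{root}}(i)=\sum_\iota\prod_v
g_v\bigl(\iota(v),(\iota(c))_c\bigr),
\]
where $\iota$ ranges over the labellings of all nodes by indices with
$\iota(\mathrm{root})=i$. A labelling is a short string. So this is a
single long sum of products, and Lemma~\ref{lem:closure} applies. \qed
\end{proof}

\paragraph{Computing iterated resultants.}
Let $A$ and $B$ have degrees at most $p$ and $q$ in $y$. We write
$\Res_y^{p,q}(A,B)$ for their Sylvester resultant with formal degrees $p$
and $q$. It is homogeneous of degree $q$ in the coefficients of $A$ and of
degree $p$ in those of $B$. If $A=a\prod_{i=1}^p(y-\alpha_i)$, it equals
$a^q\prod_iB(\alpha_i)$ (Poisson's formula).

\begin{definition}
A \emph{resultant expression} is a binary tree. Each node $v$ has a value
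$A_v$, which is an integer polynomial, and for each variable $z$ a formal
degree $d_v(z)\ge\deg_zA_v$. These are given at the leaves. An internal
node $v$, with left child $v_0$ and right child $v_1$, is of one of two
kinds.
\begin{itemize}
\item It is a \emph{product}: $A_v=A_{v_0}A_{v_1}$ and
$d_v=d_{v_0}+d_{v_1}$.
\item It \emph{eliminates} a variable $y$: with $p=d_{v_0}(y)$ and
$q=d_{v_1}(y)$, we have $A_v=\Res_y^{p,q}(A_{v_0},A_{v_1})$, $d_v(y)=0$,
and $d_v(z)=q\,d_{v_0}(z)+p\,d_{v_1}(z)$ for $z\ne y$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:res}
Consider a family of resultant expressions with a short number of nodes
and long formal degrees at the leaves. If the trees, these degrees and the
polynomials at the leaves are explicit, then so are the values at the
roots.
\end{proposition}

\begin{proof}
Let $D\ge1$ bound the formal degrees of the leaves. By induction, a node
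with $r$ leaves below it has formal degrees at most $(2D)^r/2$. So all
formal degrees are bounded by a long number $E$, and they can be computed
in short time from those of the leaves.

We first deform the leaves into monomials. Let $\pi_v$ be the product of
$z^{d_v(z)}$ over the variables $z$ such that $v$ has a strict ancestor
eliminating $z$ and lies in the left subtree of the nearest one. At a
product, $\pi_v=\pi_{v_0}\pi_{v_1}$. At a node eliminating $y$, we have
$\pi_{v_0}=y^p\pi'$, where $\pi'$ and $\pi_{v_1}$ do not contain $y$, and
\[
\pi_v=(\pi')^q\,\pi_{v_1}^p=\Res_y^{p,q}(\pi_{v_0},\pi_{v_1}).
\]
At each leaf replace $A_v$ by $\pi_v+\tau(A_v-\pi_v)$, for a new variable
$\tau$, and let $\tilde A_v$ be the resulting values at all nodes. Then
$\tilde A_v$ equals $\pi_v$ at $\tau=0$ and $A_v$ at $\tau=1$. Its degree
in $\tau$ is at most $E$, since $\tau$ may be given formal degree $1$ at
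the leaves. Hence
\[
\Lambda_v=\log(\tilde A_v/\pi_v)
\]
is a power series in $\tau$ without constant term. Its coefficient of
$\tau^j$ is a Laurent polynomial with exponents in $[-jE,jE]$.

At a product, $\Lambda_v=\Lambda_{v_0}+\Lambda_{v_1}$. We claim that at a
node eliminating $y$,
\begin{equation}\label{eq:log}
\Lambda_v=q\,[y^0]\Lambda_{v_0}+p\,[y^0]\Lambda_{v_1}
-\sum_{j\ge1}j\,\bigl([y^{-j}]\Lambda_{v_0}\bigr)
\bigl([y^{j}]\Lambda_{v_1}\bigr),
\end{equation}
where $[y^j]$ extracts the coefficient of $y^j$. It suffices to check this
when the variables other than $y$ and $\tau$ take nonzero complex values
and $\tau$ is small. We can then write
\[
\tilde A_{v_0}/\pi_{v_0}=a\prod_{i=1}^p(1-\alpha_i/y),\qquad
\tilde A_{v_1}/\pi_{v_1}=b\prod_{l=1}^q(1-\beta_ly),
\]
with $a,b$ close to $1$ and $\alpha_i,\beta_l$ close to $0$. By
homogeneity and Poisson's formula,
$\tilde A_v/\pi_v=a^qb^p\prod_{i,l}(1-\alpha_i\beta_l)$. Therefore
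\[
\Lambda_v=q\log a+p\log b-\sum_{j\ge1}\frac1j
\Bigl(\sum_i\alpha_i^j\Bigr)\Bigl(\sum_l\beta_l^j\Bigr).
\]
Expanding on $|y|=1$ gives $[y^0]\Lambda_{v_0}=\log a$,
$[y^{-j}]\Lambda_{v_0}=-\frac1j\sum_i\alpha_i^j$,
$[y^0]\Lambda_{v_1}=\log b$ and
$[y^{j}]\Lambda_{v_1}=-\frac1j\sum_l\beta_l^j$. This
proves~\eqref{eq:log}.

Now let each node carry the coefficients of $\Lambda_v$ modulo
$\tau^{E+1}$. At the leaves they are explicit, by the series of the
logarithm. At internal nodes they are given by a sum or
by~\eqref{eq:log}, which have degree at most one in each child. By
Lemma~\ref{lem:tree} they are explicit at the root. There $\pi_v=1$, so
$\tilde A_v$ is the truncation of $\sum_{j\le E}\Lambda_v^j/j!$ modulo
$\tau^{E+1}$. It remains to set $\tau=1$. \qed
\end{proof}

\paragraph{Computing signs at real roots.}
A Thom encoding of a root is too large to serve as a short name. We use
instead a variant of the Budan--Fourier count. For a nonconstant
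$V\in\R[x]$, the \emph{label} of $x\in\R$ is
\[
\ell_V(x)=\sum_{0\le l<\deg V}\sgn\bigl(V^{(l)}(x)V^{(l+1)}(x)\bigr).
\]

\begin{lemma}\label{lem:label}
Distinct real roots of $V$ have distinct labels.
\end{lemma}

\begin{proof}
Fix $x$, and let $V^{(i)},\dots,V^{(j-1)}$ be a maximal block of
derivatives vanishing at $x$. For $i\le l<j$, the product
$V^{(l)}V^{(l+1)}$ is half the derivative of $(V^{(l)})^2$. So its sign is
$-1$ just before $x$, $0$ at $x$ and $1$ just after $x$. On arriving at
$x$, and again on leaving it, these terms gain $j-i\ge1$ in total, while
the term of index $i-1$, if $i>0$, loses at most $1$. Terms not attached
to a block in this way do not change. Hence $\ell_V$ is nondecreasing. At
a root of $V$ there is a block with $i=0$, so the increase is strict. \qed
\end{proof}

Let $\mathcal V$ be an explicit family of nonconstant univariate integer
polynomials with positive leading coefficients. A \emph{name} is a pair
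$(V,j)$, where $V\in\mathcal V$ is given by its index and $j$ is an
integer with $|j|\le\deg V$. It is \emph{valid} if $V$ has a real root of
odd multiplicity with label $j$. It then \emph{denotes} this root.

\begin{proposition}\label{prop:sign}
Let $P$ range over an explicit family in $\Z[x_1,\dots,x_k]$, with
$k\le L^{O(1)}$. The following predicate is explicit: the names
$(V_1,j_1),\dots,(V_k,j_k)$ are all valid, and $P$ is positive at the
point that they denote.
\end{proposition}

\begin{proof}
Let $Z$ be the multiset of tuples $z\in\C^k$ with $V_i(z_i)=0$ for all
$i$, counted with multiplicities. For $g$ in an explicit family of integer
polynomials, put
\[
N_g(u)=\Res_{x_1}\bigl(V_1(x_1),\dots\Res_{x_k}(V_k(x_k),u+g)\dots\bigr),
\]
where $V_i$ has its exact degree as formal degree. By Poisson's formula,
$N_g=\kappa\prod_{z\in Z}(u+g(z))$ with $\kappa>0$. By
Proposition~\ref{prop:res}, $N_g$ is explicit. This has two consequences.
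\begin{itemize}
\item[(a)] By Cauchy's root bound, there is a long $B$ such that all
nonzero values $|g(z)|$, $z\in Z$, lie in $[2^{-B},2^B]$.
\item[(b)] The lowest nonzero coefficient of $N_g$ is
$\kappa\prod_{g(z)\ne0}g(z)$. Nonreal tuples come in conjugate pairs, so
this coefficient is negative exactly when an odd number of real $z\in Z$
satisfy $g(z)<0$. This parity is therefore explicit.
\end{itemize}
Take $B$ as in (a) for $P$ and all products
$V_i^{(l)}(x_i)V_i^{(l+1)}(x_i)$. Let $D$ be a long bound on the degrees
of the $V_i$, and choose a short integer $\eta$ with
$9^\eta>16(k+1)D^2$. Following Newman~\cite{New64}, put
\[
H(t)=\prod_{i=0}^{2B}(2^Bt+2^i)^{2\eta},\qquad
\theta(t)=\frac{H(t)-H(-t)}{H(t)+H(-t)}.
\]
On $\R$ the denominator is positive, and $\theta$ is odd with
$|\theta|\le1$. Let $t\in[2^{-B},2^B]$. Every ratio
$|2^i-2^Bt|/(2^i+2^Bt)$ is at most $1$, and one of them is at most $1/3$.
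So $H(-t)/H(t)\le9^{-\eta}$ and $|\theta(t)-1|\le2\cdot9^{-\eta}$.
Consider
\[
G=(\theta(P)-1)^2+\sum_{i=1}^k
\Bigl(\sum_{l<\deg V_i}\theta\bigl(V_i^{(l)}(x_i)V_i^{(l+1)}(x_i)\bigr)
-j_i\Bigr)^2-\frac12 .
\]
At a real $z\in Z$, replacing $\theta$ by $\sgn$ changes $G(z)$ by at most
$8(k+1)D^29^{-\eta}<1/2$. After this replacement the value is $-1/2$ if
$P(z)>0$ and $\ell_{V_i}(z_i)=j_i$ for all $i$, and it is at least $1/2$
otherwise. So $G(z)<0$ exactly in the first case.

Multiply $G$ by $2$ and by the squares of the denominators of all
occurrences of $\theta$. This gives an explicit integer polynomial $g$
with the sign of $G$ on $\R^k$. By Lemma~\ref{lem:label}, at most one real
tuple of $Z$ has $g(z)<0$. Its multiplicity in $Z$ is the product of the
multiplicities of its coordinates. So the count in (b) is odd exactly when
the predicate holds. \qed
\end{proof}

\paragraph{Removing alternations.}
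The last tool is Toda's argument, which tolerates polynomially many
alternations when exponential time is available.

\begin{proposition}\label{prop:toda}
Let $R(z_1,\dots,z_n)$ be an explicit predicate, where $n\le L^{O(1)}$ and
$z_i\in\{0,1\}^N$ with $N$ short. For quantifiers $\qu_1,\dots,\qu_n$
given in the input, $\qu_1z_1\cdots\qu_nz_n\,R$ is explicit.
\end{proposition}

\begin{proof}
By adding dummy variables and doubling $n$, we may assume that every
quantifier is $\neg\exists$. Let $R_k(z_1,\dots,z_k)\in\{0,1\}$ be the
truth value of the formula without its first $k$ quantifiers.

By Valiant and Vazirani~\cite{VV86}, there is a polynomial-time function
$\gamma(r,z)\in\{0,1\}$, with seeds $r$ of length $N^{O(1)}$, such that
for every nonempty $Y\subseteq\{0,1\}^N$ a random seed satisfies
$\sum_{z\in Y}\gamma(r,z)=1$ with probability $\Omega(1/N)$. Take
$m=O(nN^2)$ independent seeds $r_1,\dots,r_m$. Call them \emph{good} if,
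for all $k$ and $z_1,\dots,z_{k-1}$ such that
$Y=\{z\mid R_k(z_1,\dots,z_{k-1},z)=1\}$ is nonempty, some seed has this
property for $Y$. There are at most $2^{nN}$ such prefixes, so for a
suitable $m$ the seeds are good with probability at least $3/4$.

Define integers by $f_n=R_n$ and
\[
f_{k-1}(z_1,\dots,z_{k-1})=\prod_{l=1}^m
\Bigl(1+\sum_z\gamma(r_l,z)\,f_k(z_1,\dots,z_{k-1},z)\Bigr).
\]
For good seeds, downward induction gives $f_k\equiv R_k\pmod2$. Indeed,
all factors are odd when $Y$ is empty, and some factor is even otherwise.

Place a copy of $f_k$ at each node of depth $k$ of the complete $m$-ary
tree of depth $n$, and let the $l$-th factor use the $l$-th child. This
tree has at most $2m^n=2^{L^{O(1)}}$ nodes. By Lemma~\ref{lem:tree}, $f_0$
is explicit as a function of the seeds. Finally, $R_0=1$ exactly when
$f_0$ is odd for a majority of the choices of seeds. \qed
\end{proof}

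\subsection{Building a cylindrical decomposition}\label{sub:build}

\subsubsection{Elimination step.}
We use homogeneous coordinates $\bx_i=(X_i,Y_i)$ on the projective line
$\PP=\C\cup\{\infty\}$, and represent $x\in\C$ by $(x,1)$. We define
polynomials $F_k\in\Z[\bx_1,\dots,\bx_k,u]$, for $k=n,\dots,0$, that are
homogeneous of degree $d_k$ in each $\bx_i$ and have degree at most $e_k$
in $u$.

Let $\delta\ge1$ bound the degree of every $p_j$ in every variable, and
let $\hat p_j$ be $p_j$ homogenized to degree $\delta$ in each $\bx_i$.
Put
\[
F_n=\prod_{j=1}^s\Bigl(\hat p_j+u\prod_{i=1}^n(Y_i^\delta+uX_i^\delta)\Bigr),
\qquad d_n=s\delta,\quad e_n=s(n+1).
\]
Suppose that $F_k$ is defined. Write $d=d_k$, $e=e_k$,
$\bx=(\bx_1,\dots,\bx_{k-1})$ and $\by=\bx_k$. Let
\[
M=de+2d^2+1,\qquad \mu(X,Y)=(X+uY,\;Y+u^2X).
\]
The projection of $F_k$ is the following resultant of two binary forms of
degrees $d$ and $2d$:
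\begin{equation}\label{eq:proj}
F_{k-1}(\bx;u)=\Res_{\by}\Bigl(F_k(\bx,\by;u^M),\;
F_k(\bx,\by;u)\,F_k(\bx,\mu\by;u^M)\Bigr).
\end{equation}
We can take $d_{k-1}=4d^2$ and $e_{k-1}=3dMe+de+2d^2$. These are
polynomials in $d$ and $e$, so all the $d_k$, $e_k$ and $M$ are long.

\begin{lemma}\label{lem:Fexplicit}
The polynomials $F_k$ form an explicit family.
\end{lemma}

\begin{proof}
The substitutions $u\mapsto u^M$ and $\bx_l\mapsto\mu\bx_l$ commute with
products and with resultants in later variables. So we can
unfold~\eqref{eq:proj} and push all substitutions to the leaves. After
setting every $Y_i$ to $1$, this gives a resultant expression for $F_k$
with $3^{n-k}$ leaves, each of formal degree $d_n$ in every variable
$X_i$. Each leaf comes from $F_n$ by one simultaneous substitution: $u$ is
replaced by a long power of $u$, and each $\bx_i$ is either unchanged or
replaced by $(X_i+u^{t_i}Y_i,\,Y_i+u^{2t_i}X_i)$ for a long $t_i$. The
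exponents are computed in short time from the path to the leaf. So the
leaves are explicit, and Proposition~\ref{prop:res} applies. \qed
\end{proof}

Write $\ord_u$ for the order of vanishing at $u=0$. The cells will be sets
on which the following function is constant:
\[
\nu_k(a)=\ord_uF_k(a;u),\qquad a\in\PP^k=\PP\times\dots\times\PP .
\]
We also put $\omega(\rho,\rho')=\ord_u\det(\mu\rho,\rho')$ for
$\rho,\rho'\in\PP$. For $\rho=(X,Y)$ and $\rho'=(X',Y')$, this determinant
is $(XY'-YX')+uYY'-u^2XX'$. Hence
\begin{equation}\label{eq:omega}
\omega(\rho,\rho')=
\begin{cases}
0&\text{if }\rho\ne\rho',\\
1&\text{if }\rho=\rho'\ne\infty,\\
2&\text{if }\rho=\rho'=\infty .
\end{cases}
\end{equation}
A nonzero coefficient stays nonzero under small perturbations. So $\nu_k$
and $\omega$ are \emph{upper semicontinuous}: near any point, they are at
most their value at that point.

\begin{lemma}\label{lem:order}
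Every $\nu_k$ is finite everywhere. For $k\ge1$ and $a\in\PP^{k-1}$, let
$u^mc_a(\by)$ be the lowest nonzero term in $u$ of $F_k(a,\by;u)$, and let
$\rho_1,\dots,\rho_d\in\PP$ be the roots of the form $c_a$, with
multiplicities. Then
\begin{equation}\label{eq:order}
\nu_{k-1}(a)=3dMm+\sum_i\nu_k(a,\rho_i)+\sum_{i,j}\omega(\rho_i,\rho_j),
\end{equation}
and the two sums add up to less than $M$.
\end{lemma}

\begin{proof}
At any point, $\prod_i(Y_i^\delta+uX_i^\delta)$ is a nonzero polynomial in
$u$, so $\nu_n$ is finite. Assume that $\nu_k$ is finite. We have
$F_k(a,\by;u^M)=u^{Mm}(c_a(\by)+O(u^M))$, and likewise with $\mu\by$ in
place of $\by$. By homogeneity of the resultant,
\[
F_{k-1}(a;u)=u^{3dMm}\bigl(R+O(u^M)\bigr),\qquad
R=\Res_\by\bigl(c_a(\by),\,F_k(a,\by;u)\,c_a(\mu\by)\bigr).
\]
By Poisson's formula, up to a nonzero constant,
\[
R=\prod_iF_k(a,\rho_i;u)\prod_{i,j}\det(\mu\rho_i,\rho_j).
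\]
No factor is zero, and $\deg R\le de+2d^2<M$. This
gives~\eqref{eq:order}, and shows that $\nu_{k-1}$ is finite. \qed
\end{proof}

\begin{example}
Take the single polynomial $x_1x_3-x_2$, with $\delta=1$, so that $d_3=1$,
$e_3=4$ and $M=7$. Formula~\eqref{eq:order} gives $\nu_2=2$ when
$x_1\ne0$. It gives $\nu_2=4$ when $x_1=0\ne x_2$, where the root has gone
to infinity, and $\nu_2=25$ at the origin, above which the polynomial
vanishes identically.
\end{example}

For real $a$, we also write $c_a(y)$ for the nonzero polynomial
$c_a(y,1)$.

\begin{proposition}\label{prop:delin}
Let $S\subseteq\R^{k-1}$ be connected, with $\nu_{k-1}$ constant on $S$.
There are $r\ge0$ and continuous functions $f_1<\dots<f_r$ from $S$ to
$\R$ such that, for all $a\in S$, the real roots of $c_a(y)$ are
$f_1(a),\dots,f_r(a)$. Moreover, $\nu_k$ is constant on the graph of each
$f_i$, and on the complement of these graphs in $S\times\R$.
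\end{proposition}

\begin{proof}
By Lemma~\ref{lem:order}, $m$ is the integer part of $\nu_{k-1}(a)/(3dM)$,
so it is constant on $S$. Thus $c_a$ is a nonzero form of degree $d$ that
depends continuously on $a\in S$. Also $\nu_k(a,y)=m$ whenever
$c_a(y)\ne0$.

Fix $a\in S$ and let $a'\in S$ be close to $a$. By continuity of roots in
$\PP$, the roots $\rho'_i$ of $c_{a'}$ can be numbered so that $\rho'_i$
is close to $\rho_i$. Upper semicontinuity gives
\[
\nu_k(a',\rho'_i)\le\nu_k(a,\rho_i),\qquad
\omega(\rho'_i,\rho'_j)\le\omega(\rho_i,\rho_j).
\]
Since $\nu_{k-1}(a')=\nu_{k-1}(a)$, formula~\eqref{eq:order} forces all
these inequalities to be equalities. By~\eqref{eq:omega}, $\rho'_i=\rho'_j$
if and only if $\rho_i=\rho_j$, and $\rho'_i=\infty$ if and only if
$\rho_i=\infty$.

So near each root of $c_a$ lies exactly one distinct root of $c_{a'}$. If
the former is real, so is the latter, since otherwise its conjugate would
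be a second one. If the former is not real, neither is the latter. Hence
the number of finite real roots is locally constant, these roots vary
continuously, and $\nu_k$ is locally constant along each of them. We
conclude because $S$ is connected. \qed
\end{proof}

The only \emph{cell} of level $0$ is $\R^0$. The cells of level $k$ above
a cell $S$ of level $k-1$ are the graphs of the $f_i$ and the $r+1$ bands
that they delimit in $S\times\R$. By induction, the cells of level $k$ are
connected, they partition $\R^k$, and $\nu_k$ is constant on each of them.
Put $\Phi_k(x_1,\dots,x_k)=\qu_{k+1}x_{k+1}\cdots\qu_nx_n\,\phi$.

\begin{corollary}\label{cor:const}
For every $a\in\R^{k-1}$, the truth value of $\Phi_k(a,y)$ is constant on
each interval containing no root of $c_a(y)$.
\end{corollary}

\begin{proof}
At a real point, the $j$-th factor of $F_n$ has order $1$ if $p_j$
vanishes there and $0$ otherwise. On a cell of level $n$, these orders are
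upper semicontinuous and have a constant sum, so each of them is constant.
Hence each $p_j$ has a constant sign on the cell. Next, the line above any
point of a cell of level $k-1$ meets all the cells above that cell. By
downward induction, $\Phi_k$ has a constant truth value on each cell of
level $k$. An interval as in the statement lies in a single band. \qed
\end{proof}

\subsubsection{Lifting step.}
From now on every $Y_i$ is set to $1$, so that
$F_k\in\Z[x_1,\dots,x_k,u]$. Let $\partial_k$ be the derivative in $x_k$.
Let $\mathcal S_k$ be the explicit family made of $x_k$ and of the
polynomials
\[
\partial_k^{\,j}\,[u^m]F_k(x_1,\dots,x_{k-1},x_k+\varepsilon;u),\qquad
0\le j\le d_k,\quad0\le m\le e_k,\quad\varepsilon\in\{-1,0,1\}.
\]
For $a\in\R^{k-1}$, define
\[
T(a)=\{y\in\R\mid S(a,y)=0\ne\partial_kS(a,y)
\text{ for some }S\in\mathcal S_k\}.
\]
A point $(a_1,\dots,a_k)$ is a \emph{sample point} if
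$a_i\in T(a_1,\dots,a_{i-1})$ for all $i\le k$.

\begin{lemma}\label{lem:sample}
For $a\in\R^{k-1}$, $\Phi_{k-1}(a)$ is equivalent to
$\qu_ky\in T(a)\ \Phi_k(a,y)$.
\end{lemma}

\begin{proof}
A root of a nonzero polynomial is a simple root of one of its derivatives
(possibly of order $0$). So $T(a)$ contains $0$, every real root $\alpha$
of $c_a$, and the numbers $\alpha\pm1$. By Rolle's theorem it also
contains a point between any two consecutive real roots. Thus it meets
every component of $\{y\in\R\mid c_a(y)\ne0\}$, and
Corollary~\ref{cor:const} applies. \qed
\end{proof}

A sample point is a nonsingular solution of a triangular system. We now
describe each of its coordinates separately.

\begin{lemma}\label{lem:univ}
There is an explicit family $\mathcal V$ of nonconstant univariate integer
polynomials with positive leading coefficients such that every coordinate
of every sample point is a simple root of a member of $\mathcal V$.
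\end{lemma}

\begin{proof}
Let $D=d_1+1$, which exceeds the degree in each variable of all members of
$\mathcal S_1,\dots,\mathcal S_n$. For $k\le n$ and
$\sigma=(S_1,\dots,S_k)\in\mathcal S_1\times\dots\times\mathcal S_k$, put
$\tilde S_i=S_i+ux_i^D$, with formal degree $D$ in $x_1,\dots,x_i$, and
\[
W_\sigma(z;u)=\Res_{x_1}\bigl(\tilde S_1,\dots
\Res_{x_k}(\tilde S_k,z-x_k)\dots\bigr).
\]
This family is explicit by Proposition~\ref{prop:res}. The leading
coefficient of $\tilde S_i$ in $x_i$ is $u$. So Poisson's formula gives
$W_\sigma=u^t\prod_\xi(z-\xi_k)$ for some $t$, where $\xi$ ranges over the
$D^k$ solutions, with multiplicities, of $\tilde S_1=\dots=\tilde S_k=0$
in an algebraic closure of $\C((u))$. In particular $W_\sigma\ne0$.

Let $(a_1,\dots,a_k)$ be a sample point, witnessed by $\sigma$. The
Jacobian matrix of $\sigma$ at this point is triangular with a nonzero
diagonal. By Hensel's lemma, the perturbed system has a solution
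$\xi\in\R[[u]]^k$ with $\xi(0)=(a_1,\dots,a_k)$. Divide the identity
$W_\sigma(\xi_k(u);u)=0$ by the largest power of $u$ dividing $W_\sigma$,
and set $u=0$. This shows that $a_k$ is a root of a nonzero coefficient
$[u^m]W_\sigma$, hence a simple root of one of its derivatives.

We let $\mathcal V$ consist of all nonconstant polynomials
$\partial_z^{\,j}[u^m]W_\sigma$, multiplied by the sign of their leading
coefficient. Prefixes of sample points are sample points, so all
coordinates are covered. \qed
\end{proof}

\subsection{Deciding a sentence}\label{sub:decide}

\begin{proof}[of Theorem~\ref{thm:reals}]
Encode the names over the family $\mathcal V$ of Lemma~\ref{lem:univ} by
strings of a common short length. Call a sequence $z_1,\dots,z_k$ of such
strings \emph{legal} if it consists of valid names and denotes a sample
point. By Lemma~\ref{lem:univ}, the legal extensions by one string of a
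legal sequence denoting $a$ denote exactly the points $(a,y)$ with
$y\in T(a)$.

Apply Proposition~\ref{prop:sign} to the polynomials $1$, $\pm p_j$,
$\pm S$ and $\pm\partial_kS$, for $S\in\mathcal S_k$. It follows that
legality is explicit, and so is the truth of $\phi$ at the point denoted
by a legal sequence of length $n$.

Define an explicit predicate $R(z_1,\dots,z_n)$ as follows. If the
sequence is legal, $R$ is the truth value of $\phi$ at the point that it
denotes. Otherwise, let $z_1,\dots,z_k$ be its shortest illegal prefix,
and let $R$ be true exactly when $\qu_k=\forall$. With this choice,
illegal extensions do not affect the value of a quantifier. By
Lemma~\ref{lem:sample} and downward induction, for a legal sequence
$z_1,\dots,z_k$ denoting $a$,
\[
\Phi_k(a)\iff\qu_{k+1}z_{k+1}\cdots\qu_nz_n\;R(z_1,\dots,z_n).
\]
For $k=0$, Proposition~\ref{prop:toda} shows that the truth of $\Phi$ is
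explicit.

The whole construction applies Lemmas~\ref{lem:closure}
and~\ref{lem:tree} a number of times that does not depend on $\Phi$. So
the oracle is one fixed language of CH, which lies in some $\CP h$. \qed
\end{proof}

\section{Verification algorithms for PolITA}\label{sec:verif}

We can now state the main result.

\begin{theorem}\label{thm:main}
The model checking problem of \TCTL{} over PolITA is polynomial-time
equivalent to the first-order theory of reals. It belongs to \EXPC, for
the constant $h$ of Theorem~\ref{thm:reals}, and it is \AEXP-hard. Its
restriction to linear instances is \AEXP-complete.
\end{theorem}

This section gives the reduction to the theory of reals. The proof is
completed in Section~\ref{sec:lower}.

\subsection{Bounding the length of paths}

A set $G$ of configurations has \emph{width} at most $b$ if, for every
state $q$ and every $a\in\R^{\lambda(q)-1}$, the real line can be
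partitioned into at most $b$ intervals (possibly points) on each of which
the truth of $(q,a,y)\in G$ does not depend on $y$. We identify a formula
with the set of configurations that satisfy it. Let $\|\psi\|$ be the
number of nodes in the syntax tree of $\psi$.

\begin{lemma}\label{lem:width}
A formula $\psi$ whose constraints have degree at most $d$ has width at
most $(2d+1)2^{\|\psi\|}$.
\end{lemma}

\begin{proof}
Atoms have width at most $2d+1$, and negation preserves width. Suppose
that $\varphi$ and $\chi$ have widths at most $b$ and $b'$, and fix $q$
and $a$. The common refinement of their partitions has at most $b+b'$
intervals, which settles conjunction.

Let $I$ be one of these intervals. If $\chi$ holds on $I$, then
$\E\varphi\U\chi$ and $\Al\varphi\U\chi$ hold on $I$. If neither $\varphi$
nor $\chi$ holds on $I$, both fail on $I$. Otherwise
$\varphi\wedge\neg\chi$ holds on $I$. Let $y<y'$ be in $I$. Any run from
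$(q,a,y')$ can be prefixed by a delay of $y'-y$ to give a run from
$(q,a,y)$, and this does not change whether it satisfies $\varphi\U\chi$.
So, within $I$, $\E\varphi\U\chi$ holds on an initial segment and
$\Al\varphi\U\chi$ holds on a final segment. Each of them thus has width
at most $2(b+b')$, and the bound follows by induction. \qed
\end{proof}

A \emph{$G$-move} is a discrete step between two configurations of $G$, or
a time step whose configurations, endpoints included, all lie in $G$. We
write $s\to_Gs'$ for a $G$-move, and $\to_G^*$ for the transitive closure
of this relation. Both are reflexive on $G$, since delays may be zero.

\begin{lemma}\label{lem:short}
Let $G$ have width at most $b$, and let $K=2b|Q|(|\Delta|+1)$. If
$s\to_G^*s'$, then there is a path from $s$ to $s'$ with at most $(K+1)^n$
$G$-moves.
\end{lemma}

\begin{proof}
Assume $s\ne s'$ and take a shortest path. It repeats no configuration.
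Call \emph{$k$-factor} a block of consecutive configurations of level at
least $k$. Along a $k$-factor, $x_1,\dots,x_{k-1}$ are constant. Hence a
transition that assigns $x_k$ always leads to the same configuration, and
it occurs at most once. These assignments cut the factor into at most
$|\Delta|+1$ pieces, along each of which $x_k$ is nondecreasing.

Suppose that a piece has more than $2b|Q|$ configurations of level $k$.
Then three of them have the same state and lie in the same interval of the
partition for $G$. This interval is contained in $G$, so one time step
joins the first to the third. This contradicts minimality.

A $k$-factor therefore has at most $K$ configurations of level $k$, and
the rest of it forms at most $K+1$ $(k+1)$-factors. If $N_k$ is the
largest number of configurations in a $k$-factor, then
$N_k+1\le(K+1)(N_{k+1}+1)$ and $N_{n+1}=0$. So $N_1<(K+1)^n$. \qed
\end{proof}

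Code states by integers, so that configurations are tuples of reals. If
$G$ is semi-algebraic and has finite width, Lemma~\ref{lem:short} shows
that $\to_G^*$ is semi-algebraic. We use this to replace infinite runs by
cycles.

\begin{lemma}\label{lem:lasso}
Let $G$ be semi-algebraic and of finite width. Some run from $s$ has all
its positions in $G$ if and only if $s\to_G^*s'$ for some $s'$ such that
\begin{itemize}
\item either every time step from $s'$ is a $G$-move,
\item or there is a discrete $G$-move from $s'$ to some $s''$ with
$s''\to_G^*s'$.
\end{itemize}
\end{lemma}

\begin{proof}
The condition is clearly sufficient. It is also necessary for a run that
ends with an infinite delay. Consider a run in $G$ with infinitely many
discrete steps, and let $k$ be the least level that it visits infinitely
often. After a finite prefix, all levels are at least $k$, and
$(x_1,\dots,x_{k-1})$ keeps a constant value $a$. If some transition
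assigning $x_k$ is fired infinitely often, its target configuration
repeats, which gives the required cycle.

Otherwise, after a longer prefix, $x_k$ is never assigned. The run then
alternates time steps at level $k$ with paths from $(q_i,a,y_i)$ to
$(q_{i+1},a,y_i)$ that begin with a discrete step. Here the $q_i$ have
level $k$ and $y_1\le y_2\le\cdots$. For states $q,q'$ of level $k$, let
$J_{q,q'}$ be the set of $y$ such that some path of $G$-moves beginning
with a discrete step leads from $(q,a,y)$ to $(q',a,y)$. This set is
semi-algebraic, hence a finite union of intervals. As the sequence $(y_i)$
is monotone, from some rank on its terms all belong to the same sets
$J_{q,q'}$. Choose $i<j$ beyond this rank with $q_i=q_j$. For $i\le l<j$
we have $y_l\in J_{q_l,q_{l+1}}$, and so $y_i\in J_{q_l,q_{l+1}}$. Joining
the corresponding paths gives a cycle through $(q_i,a,y_i)$. \qed
\end{proof}

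\subsection{Reduction to the theory of reals}

\begin{proposition}\label{prop:upper}
From $\A$ and $\psi$ one can compute in polynomial time a sentence over
$\R$ that is true if and only if $\A$ satisfies $\psi$. For a linear
instance, the sentence does not use multiplication.
\end{proposition}

\begin{proof}
We first give a polynomial number of predicates, each defined from the
previous ones by a first-order formula of polynomial size. There is one
predicate for each subformula of $\psi$, which also shows inductively that
the subformulas are semi-algebraic. Atoms and Boolean operators are
immediate. Binary coefficients and exponents are expressed with auxiliary
variables, by repeated doubling and squaring.

For a subformula $\E\varphi\U\chi$ or $\Al\varphi\U\chi$, let $G$ be
$\varphi\vee\chi$ or $\neg\chi$. The relation $R_0={\to_G}$ is definable
from $G$ and the transitions of $\A$. Put
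\[
R_{i+1}(s,s')\iff\exists s''\,\bigl(R_i(s,s'')\wedge R_i(s'',s')\bigr).
\]
By Lemmas~\ref{lem:width} and~\ref{lem:short}, ${\to_G^*}=R_t$ for
$t=\lceil n\log_2(K+1)\rceil$, which is polynomial in the input length. By
Lemma~\ref{lem:lasso}, we can then define the predicate
$\mathit{Stay}_G(s)$ stating that some run from $s$ remains in $G$. We
claim that
\begin{align*}
s\models\E\varphi\U\chi&\iff
\exists s'\,(s\to^*_{\varphi\vee\chi}s'\wedge s'\models\chi),\\
s\not\models\Al\varphi\U\chi&\iff\mathit{Stay}_{\neg\chi}(s)\vee
\exists s'\,(s\to^*_{\neg\chi}s'\wedge s'\not\models\varphi).
\end{align*}
The first line holds because every finite path extends to a run. For the
second, Lemma~\ref{lem:width} cuts each delay of a run into finitely many
segments on which $\varphi$ and $\chi$ are constant. If no segment
satisfies $\chi\vee\neg\varphi$, the run remains in $\neg\chi$ and
violates $\varphi\U\chi$. Otherwise, the run satisfies $\varphi\U\chi$
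exactly when the first such segment satisfies $\chi$. This shows that a
violating run yields one of the two disjuncts. Conversely, each disjunct
yields a violating run.

It remains to remove the definitions without an exponential blow-up. We
use a classical device~\cite{FR79}. Number all the defined predicates
$P_1,\dots,P_m$, and give them the same arity. We build formulas
$\Theta_i(j,\bar z,b)$, free of defined predicates, which for
$j\in\{1,\dots,i\}$ and $b\in\{0,1\}$ state that $b$ is the truth value of
$P_j(\bar z)$. This property is expressed by a formula of polynomial size
over $P_1,\dots,P_{i-1}$, which we put in prenex form. Let
$P_{j_1}(\bar t_1),\dots,P_{j_r}(\bar t_r)$ be the defined atoms in its
matrix, and let $B$ be the matrix with the $l$-th of them replaced by
$b_l=1$. To obtain $\Theta_i$, replace the matrix by
\begin{multline*}
\exists b_1,\dots,b_r\in\{0,1\}\ \Bigl(B\wedge\forall j',\bar z',b'\\
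\Bigl(\bigvee_l(j',\bar z',b')=(j_l,\bar t_l,b_l)\Bigr)
\Rightarrow\Theta_{i-1}(j',\bar z',b')\Bigr).
\end{multline*}
The formula $\Theta_{i-1}$ occurs only once, so the sizes add up and
$\Theta_m$ has polynomial size. The required sentence applies $\Theta_m$
to the index of the predicate for $\psi$, the initial configuration and
$b=1$. Multiplication is only used for nonlinear polynomials of the
instance. \qed
\end{proof}

\section{Lower bounds and extensions}\label{sec:lower}

\subsection{PolITA \emph{vs} the theory of reals}

\begin{proposition}\label{prop:lower}
The theory of reals reduces to model checking, even for automata without
guards or assignments. Sentences without multiplication reduce to linear
instances.
\end{proposition}

\begin{proof}
Start from a prenex sentence with polynomials of degree at most two (at
most one if there is no multiplication). Replace each variable by a
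difference of two variables with the same quantifier. We obtain
$\Phi=\qu_1x_1\cdots\qu_nx_n\,\phi$, where the variables now range over
$\R_{\ge0}$. Define $\Phi_k$ as before.

Let $\A$ have states $q_1,\dots,q_{n+1}$, with $\lambda(q_k)=k$ and $q_1$
initial, and one transition from $q_k$ to $q_{k+1}$ for each $k\le n$. Put
$\psi_n=\phi$ and
\[
\psi_{k-1}=
\begin{cases}
\mathsf{EF}(q_{k+1}\wedge x_{k+1}=0\wedge\psi_k)&\text{if }\qu_k=\exists,\\
\neg\mathsf{EF}(q_{k+1}\wedge x_{k+1}=0\wedge\neg\psi_k)
&\text{if }\qu_k=\forall.
\end{cases}
\]
The configurations reachable from $(q_k,a,0)$ that satisfy
$q_{k+1}\wedge x_{k+1}=0$ are exactly the $(q_{k+1},(a,y),0)$ with
$y\ge0$. By downward induction, $(q_k,a,0)$ satisfies $\psi_{k-1}$ if and
only if $\Phi_{k-1}(a)$ holds. So $\A$ satisfies $\psi_0$ if and only if
$\Phi$ is true. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} give the equivalence,
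and Theorem~\ref{thm:reals} gives the upper bound. The same propositions
show that the linear case is equivalent to the theory of $(\R,+,<,0,1)$.
Berman~\cite{Ber80} proved this theory complete for alternating
exponential time with linearly many alternations. By padding, it is
\AEXP-complete. \qed
\end{proof}

\begin{corollary}
Model checking \TCTL{} over PolITA is in EXPSPACE. If it is EXPSPACE-hard,
then $\mathrm{EXPSPACE}=\EXPC$ and the exponential counting hierarchy
collapses. If $\mathrm P=\mathrm{PP}$, it is in EXPTIME. The last two
statements also hold for the theory of reals.
\end{corollary}

\begin{proof}
The class \EXPC{} is closed under reductions, and EXPSPACE contains the
whole exponential counting hierarchy. If $\mathrm P=\mathrm{PP}$, then
$\CP h=\mathrm P$. \qed
\end{proof}

\subsection{Parameters}

As in~\cite{BHPSS15}, the polynomials of an instance may contain real
parameters. Lemmas~\ref{lem:width}, \ref{lem:short} and~\ref{lem:lasso}
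hold for arbitrary real coefficients, with bounds that do not depend on
them. So the construction of Proposition~\ref{prop:upper}, with the
parameters as free variables, defines the set of parameter values for
which $\A$ satisfies $\psi$. Any first-order question about this set, with
any number of alternations, is therefore in \EXPC{} as well.

\section{Conclusion}\label{sec:conc}

Model checking \TCTL{} over PolITA has exactly the complexity of the
first-order theory of reals, and both lie between \AEXP{} and a fixed
level of the exponential counting hierarchy. Closing this gap for either
problem would close it for the other. We have not tried to minimize the
level, and its inclusion in EXPSPACE is not known to be strict. Our
procedure is meant as a complexity bound. For a fixed number of clocks and
degrees written in unary, the algorithm of~\cite{BHPSS15} runs in
polynomial time and remains preferable. Two questions left open are the
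exact complexity of reachability, and whether the reduction extends to the
auxiliary clocks of~\cite{BHPSS15}.

\begin{thebibliography}{99}

\bibitem{ABKM09} E.~Allender, P.~B\"urgisser, J.~Kjeldgaard-Pedersen,
P.\,B.~Miltersen. On the complexity of numerical analysis. SIAM J.
Comput. 38 (2009).

\bibitem{AH94} E.~Allender, U.~Hertrampf. Depth reduction for circuits of
unbounded fan-in. Inf. Comput. 112 (1994).

\bibitem{AD94} R.~Alur, D.\,L.~Dill. A theory of timed automata. Theor.
Comput. Sci. 126 (1994).

\bibitem{AGS26} R.~Andrews, A.~Garg, \'E.~Schost. Hilbert's
Nullstellensatz is in the counting hierarchy. arXiv:2602.17904 (2026).

\bibitem{AW24} R.~Andrews, A.~Wigderson. Constant-depth arithmetic
circuits for linear algebra problems. FOCS (2024).

\bibitem{BKR86} M.~Ben-Or, D.~Kozen, J.~Reif. The complexity of elementary
algebra and geometry. J. Comput. Syst. Sci. 32 (1986).

\bibitem{BH09} B.~B\'erard, S.~Haddad. Interrupt timed automata. FoSSaCS
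(2009).

\bibitem{BH22} B.~B\'erard, S.~Haddad. Revisiting reachability in
polynomial interrupt timed automata. Inf. Process. Lett. 174, 106208
(2022).

\bibitem{BHPSS15} B.~B\'erard, S.~Haddad, C.~Picaronny, M.~Safey El Din,
M.~Sassolas. Polynomial interrupt timed automata. arXiv:1504.04541 (2015).

\bibitem{BHPSS21} B.~B\'erard, S.~Haddad, C.~Picaronny, M.~Safey El Din,
M.~Sassolas. Polynomial interrupt timed automata: Verification and
expressiveness. Inf. Comput. 277, 104580 (2021).

\bibitem{BHS12} B.~B\'erard, S.~Haddad, M.~Sassolas. Interrupt timed
automata: Verification and expressiveness. Formal Methods Syst. Des. 40
(2012).

\bibitem{Ber80} L.~Berman. The complexity of logical theories. Theor.
Comput. Sci. 11 (1980).

\bibitem{Bur09} P.~B\"urgisser. On defining integers and proving
arithmetic circuit lower bounds. Comput. Complexity 18 (2009).

\bibitem{Can90} J.~Canny. Generalised characteristic polynomials. J. Symb.
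Comput. 9 (1990).

\bibitem{Col75} G.\,E.~Collins. Quantifier elimination for real closed
fields by cylindrical algebraic decomposition. In Automata Theory and
Formal Languages, LNCS 33 (1975).

\bibitem{FR79} J.~Ferrante, C.\,W.~Rackoff. The Computational Complexity
of Logical Theories. Lecture Notes in Mathematics 718, Springer (1979).

\bibitem{HKPV98} T.\,A.~Henzinger, P.\,W.~Kopke, A.~Puri, P.~Varaiya.
What's decidable about hybrid automata? J. Comput. Syst. Sci. 57 (1998).

\bibitem{HAB02} W.~Hesse, E.~Allender, D.\,A.\,M.~Barrington. Uniform
constant-depth threshold circuits for division and iterated
multiplication. J. Comput. Syst. Sci. 65 (2002).

\bibitem{MPP19} S.~McCallum, A.~Parusi\'nski, L.~Paunescu. Validity proof
of Lazard's method for CAD construction. J. Symb. Comput. 92 (2019).

\bibitem{Mei26} A.~Meiburg. $\exists\R\subseteq\mathsf{CH}$.
arXiv:2610.10514 (2026).

\bibitem{New64} D.\,J.~Newman. Rational approximation to $|x|$. Michigan
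Math. J. 11 (1964).

\bibitem{OAI26} OpenAI. Existential--universal real sentences in the
counting hierarchy. Preprint, \texttt{github.com/openai/math} (October
2026).

\bibitem{Ren92} J.~Renegar. On the computational complexity and geometry
of the first-order theory of the reals, Parts I--III. J. Symb. Comput. 13
(1992).

\bibitem{Tod91} S.~Toda. PP is as hard as the polynomial-time hierarchy.
SIAM J. Comput. 20 (1991).

\bibitem{VV86} L.\,G.~Valiant, V.\,V.~Vazirani. NP is as easy as detecting
unique solutions. Theor. Comput. Sci. 47 (1986).

\end{thebibliography}
\end{document}
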